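\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{con}{Assumption}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{\Large\bf Well-posedness and compact supports for the stochastic heat equation with stable jumps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\begin{abstract}
We prove three results on nonnegative, finite-mass solutions of $\partial_tu=\frac12\Delta u+u^\gamma\dot L$ on $\R^d$, where $\dot L$ is a one-sided $\alpha$-stable space-time white noise and $1<\alpha<\min\{2,1+2/d\}$. First, if $1<\gamma<(1+2/d)/\alpha$, there is a global strong solution, and it is pathwise unique. Second, if $\gamma\ge(1+2/d)/\alpha$, there is no nonzero solution, even locally in time. Third, for every $0<\gamma<1$, all solutions have the compact support property and die out in finite time. This removes the lower bounds on $\gamma$ in a theorem of Hughes. We also find the exact order of the tail of the size of the support.

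\medskip
\noindent{\bf Keywords:} stochastic heat equation, stable noise, pathwise uniqueness, critical exponent, compact support property, cut-off method.
\end{abstract}

\section{Introduction}

This paper is about the equation
\begin{equation}\label{eq:main}
\partial_tu=\tfrac12\Delta u+\sigma(u)\dot L,\qquad u(0)=\mu,\qquad u\ge0,
\end{equation}
on $\R^d$. Here $\mu$ is a finite measure, $\dot L$ is an $\alpha$-stable space-time white noise without negative jumps, and the model coefficient is $\sigma(u)=u^\gamma$.

For Gaussian white noise and $d=1$, the role of $\gamma$ is well understood. If $\gamma<1$, compactly supported data give compactly supported solutions; see Shiga \cite{Sh}, Mueller and Perkins \cite{MP} and Krylov \cite{Kr}. If $\gamma>1$, the solution on a bounded spatial domain is global for $\gamma<3/2$ (Mueller \cite{Mu91}) and for $\gamma=3/2$ (Salins \cite{Sa}), and it can explode for $\gamma>3/2$ (Mueller \cite{Mu00}). Uniqueness for $\gamma>1$ is easy there, because solutions are continuous and $\sigma$ is Lipschitz on bounded sets.

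The stable case was introduced by Mueller \cite{Mu98} for $\alpha<1$ and by Mytnik \cite{My} for $\alpha>1$. Mytnik constructed weak solutions when $\alpha$ and $\alpha\gamma$ are smaller than $1+2/d$. He proved uniqueness in law for $\alpha\gamma=1$, in which case $u$ is the density of a super-Brownian motion with stable branching. Yang and Zhou \cite{YZ} obtained pathwise uniqueness for $d=1$ and certain $\gamma<1$. The linear equation is studied in \cite{BJ,BCL,BL}, and other coefficients of at most linear growth in \cite{Ch,Ji}.

Two features separate this case from the Gaussian one. Every jump of the noise adds a Dirac mass to $u$, so the solution is unbounded on every time interval on which the noise acts. Moreover, the noise has no moment of order $\alpha$. One can therefore neither stop the solution when it becomes large nor run the usual moment estimates.

Our first aim is to prove strong existence and pathwise uniqueness for $1<\gamma<(1+2/d)/\alpha$. As far as we know, no uniqueness result was available in this range. The method comes from the work of Brze\'zniak, Peng and Zhai \cite{BPZ} on the 2D Navier--Stokes equations with jumps, which builds on \cite{BM,dBD}. They cut off the nonlinearity by a function of a running path norm of the solution and estimate it path by path, before any expectation is taken. In this way no higher moments of the jumps are needed. We apply this device to the noise coefficient, with the norm of $L^{\alpha\gamma}([0,t]\times\R^d)$. This norm is continuous in $t$ although $u$ is unbounded, and the fixed point argument then needs only a first moment.

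Our second aim is to show that this range is optimal. For $\gamma\ge(1+2/d)/\alpha$, no solution with $\mu\neq0$ exists on any time interval. The threshold is formally $3/2$ when $\alpha=2$ and $d=1$, but the critical exponent now lies on the ill-posed side.

Our third aim is the compact support property. Hughes \cite{Hu} proved it for $2-\alpha<\gamma<1$ if $d=1$, and for $1/\alpha\le\gamma<1$ if $d\ge2$. To our knowledge the remaining exponents have stayed open. We prove it for all $0<\gamma<1$ in all dimensions $d<2/(\alpha-1)$, together with extinction in finite time and sharp tail bounds. Running norms are again the tool: we stop the solution as soon as one of its integrals over a nested family of cylinders reaches a prescribed level.

Some ingredients are known. Weak-type bounds for stable integrals in terms of their inner clock go back to \cite{GM,RW}. Bounding the clock by the nonnegativity of the mass is an idea found in \cite{Mu91,Kr,My,Hu}. Iteration over nested regions is De Giorgi's method; see \cite{HWW} for a stochastic version and \cite{Kr,Hu} for iterations in the support problem. The new step in the support problem is an interior $L^s$ bound, with $s>1$, that is \emph{linear} in the mass in a larger cylinder. It allows us to interpolate when $\alpha\gamma<1$.

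We do not treat the exponent $\gamma=1$, initial data of infinite mass, or uniqueness for $\gamma<1$.

Section \ref{s:2} sets up the equation and proves the estimates used throughout. Section \ref{s:3} contains the well-posedness result, Theorem \ref{t:wp}, and Section \ref{s:4} the nonexistence result, Theorem \ref{t:non}. In Section \ref{s:5} we state Theorem \ref{t:csp} on supports and deduce it from a local estimate, which is verified in Section \ref{s:6}. Appendix \ref{s:A} recalls the stochastic integral that we use.

\section{The stochastic heat equation with stable noise}\label{s:2}

Throughout the paper
\[
p:=1+\tfrac2d,\qquad 1<\alpha<\min\{2,p\}.
\]

\begin{con}\label{a:N}
The filtered probability space $(\Omega,\mathcal F,\mathbb F,\Pp)$ satisfies the usual conditions. It carries an $\mathbb F$-Poisson random measure $N$ on $\R_+\times\R^d\times(0,\infty)$ with intensity
\[
m=dt\,dx\,\nu(dz),\qquad \nu(dz)=\frac{\alpha(\alpha-1)}{\Gamma(2-\alpha)}z^{-1-\alpha}\,dz.
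\]
We set $\widetilde N=N-m$ and $L(dt,dx)=\int z\,\widetilde N(dt,dx,dz)$.
\end{con}

The normalization is such that
\begin{equation}\label{eq:lap}
\int_0^\infty(e^{-az}-1+az)\,\nu(dz)=a^\alpha,\qquad a\ge0.
\end{equation}
For a predictable field $g$ we write
\[
A_t(g)=\int_0^t\!\!\int_{\R^d}|g|^\alpha\,dx\,ds,\qquad M_t(g)=\int_0^t\!\!\int_{\R^d}g\,dL .
\]
We call $A(g)$ the clock of $g$. If it is a.s.\ finite at all times, then $M(g)$ is a c\`adl\`ag local martingale.

The norm of $L^q([0,t]\times\R^d)$ is denoted by $\|\cdot\|_{q,t}$, and $\|\cdot\|_q=\|\cdot\|_{q,\infty}$. Let $G_t(x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ for $t>0$, and $G_t=0$ for $t\le0$. Then
\begin{equation}\label{eq:G}
\|G\|_{q,T}<\infty\ \text{ for }1\le q<p,\qquad \|\nabla G\|_{s,T}<\infty\ \text{ for }1\le s<\tfrac{d+2}{d+1}.
\end{equation}
The initial datum $\mu$ is always a deterministic finite nonnegative measure, with total mass $|\mu|$. We put $G\mu(t,x)=(G_t*\mu)(x)$, $\D=\partial_t+\frac12\Delta$ and
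\[
G^*\varphi(s,y)=\int_s^\infty\!\!\int_{\R^d}G_{t-s}(x-y)\varphi(t,x)\,dx\,dt .
\]
For $\varphi\in C_c^\infty([0,\infty)\times\R^d)$ we have $\D G^*\varphi=-\varphi=G^*\D\varphi$. We fix $\phi\in C_c^\infty(B_1)$ with $0\le\phi\le1$ and $\phi=1$ on $B_{1/2}$, and set $\phi_R=\phi(\cdot/R)$.

\begin{definition}\label{d:sol}
A pair $(u,g)$ of nonnegative predictable fields is admissible, with initial datum $\mu$, if
\begin{itemize}
\item[(1)] a.s., $\|u\|_{1,T}<\infty$ for all $T$ and $g\in L^\alpha_{loc}([0,\infty)\times\R^d)$;
\item[(2)] for every $\Phi\in C_c^\infty([0,\infty)\times\R^d)$, the process
\[
Y^\Phi_t:=\langle\mu,\Phi(0)\rangle+\int_0^t\!\!\int_{\R^d}u\,\D\Phi\,dx\,ds+M_t(\Phi g)
\]
satisfies $Y^\Phi_\infty=0$ a.s.
\end{itemize}
We call $u$ a solution of \eqref{eq:main} if $(u,\sigma(u))$ is admissible. We call it a solution up to a stopping time $\tau$ if $(u,\sigma(u)\one_{[0,\tau]})$ is admissible. Fields that agree $\Pp\otimes dt\otimes dx$-a.e.\ are identified.
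\end{definition}

This is the equation in the sense of distributions, with no moment or path regularity assumed. It includes the densities of the measure-valued solutions in \cite{My,Hu}.

Fix $q\in(\alpha,p)$ and put $r=q\wedge2$ and $\Psi(a)=|a|\wedge|a|^r$. Let $k\in L^q(\R_+\times\R^d)$, extended by zero to negative times. Let $h(s,y,z)$ be predictable with $\int\Psi(h)\,dm<\infty$ a.s. We use the $L^q$-valued integral
\[
I_k[h]=\int k(\cdot-s,\cdot-y)\,h(s,y,z)\,\widetilde N(ds,dy,dz)
\]
of Appendix \ref{s:A}. If $h$ satisfies the integrability condition on bounded time intervals, the stochastic convolution $\K[h]$ is the predictable field that equals $I_{G\one_{[0,T]}}[h\one_{[0,T]}]$ on each $[0,T]\times\R^d$. We abbreviate $\K g=\K[gz]$. Two properties from the appendix are used repeatedly:
\begin{itemize}
\item[(K1)] $\iint\varphi\,\K g\,dx\,dt=M_\infty(g\,G^*\varphi)$ for $\varphi\in C_c^\infty([0,\infty)\times\R^d)$;
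\item[(K2)] $\K[h]=\K[h\one_{[0,\tau]}]$ on $[0,\tau]\times\R^d$ for every stopping time $\tau$.
\end{itemize}

The first lemma bounds the convolution by the clock.

\begin{lemma}\label{l:up}
There is $C=C(\alpha,q)$ such that, for all $\lambda>0$,
\begin{equation}\label{eq:up0}
\Pp\big(\|I_k[h]\|_q>\lambda\|k\|_q\big)\le C\,\E\Big[1\wedge\int\Psi(h/\lambda)\,dm\Big].
\end{equation}
If $|h|\le|g|z$ for a predictable field $g$ with $A_\infty(g)<\infty$ a.s., then
\begin{align}
\Pp\big(\|I_k[h]\|_q>\lambda\|k\|_q\big)+\Pp\big(\sup_t|M_t(g)|>\lambda\big)&\le C\,\E\big[1\wedge\lambda^{-\alpha}A_\infty(g)\big],\label{eq:up1}\\
\E\|I_k[h]\|_q&\le C\|k\|_q\,\E\|g\|_\alpha.\label{eq:up2}
\end{align}
If $|h_j|\le|g|z$, $\E\|g\|_\alpha<\infty$ and $h_j\to0$ pointwise, then $\E\|I_k[h_j]\|_q\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:up}]
By homogeneity we may take $\lambda=\|k\|_q=1$ in \eqref{eq:up0}. Let $J_t$ be the integral of $\Psi(h)\,dm$ up to time $t$, and let $\tau=\inf\{t:J_t\ge1\}$. Since $J$ is continuous, $J_\tau=1\wedge J_\infty$, and $\Pp(\tau<\infty)\le\E J_\tau$. Put
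\[
h'=h\one_{\{|h|\le1\}}\one_{[0,\tau]},\qquad h''=h\one_{\{|h|>1\}}\one_{[0,\tau]}.
\]
On $\{\tau=\infty\}$ we have $I_k[h]=I_k[h']+I_k[h'']$. By \eqref{eq:type},
\[
\E\|I_k[h']\|_q^r\le C\,\E J_\tau,\qquad \E\|I_k[h'']\|_q\le2\,\E J_\tau .
\]
Markov's inequality gives \eqref{eq:up0}. With Doob's inequality, the same argument applies to the supremum of a scalar integral.

Since $1<\alpha<r$, we have $\int\Psi(az)\,\nu(dz)=C|a|^\alpha$, and \eqref{eq:up1} follows. Integrating \eqref{eq:up1} in $\lambda$ gives \eqref{eq:up2}, because $\int_0^\infty(1\wedge\lambda^{-\alpha}a)\,d\lambda=Ca^{1/\alpha}$. For the last claim, integrate \eqref{eq:up0} in $\lambda$ and use dominated convergence.
\end{proof}

The second lemma bounds the clock by the mass that the noise can consume.

\begin{lemma}\label{l:low}
Let $g\ge0$ be predictable, with $A_t(g)<\infty$ a.s.\ for all $t$. Let $F\ge0$ be a continuous, adapted, nondecreasing process such that $M_t(g)+F_t\ge0$ for all $t$. Then, for every stopping time $\tau\le\infty$ and every $\lambda>0$,
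\begin{equation}\label{eq:low}
\E\big[1\wedge\lambda^{-\alpha}A_\tau(g)\big]\le2\lambda^{-1}\,\E F_\tau .
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:low}]
We may assume that $\E F_\tau<\infty$. Set
\begin{equation}\label{eq:W}
W_t=\exp\big(-\lambda^{-1}(M_t(g)+F_t)-\lambda^{-\alpha}A_t(g)\big)\in(0,1].
\end{equation}
By the It\^o formula and \eqref{eq:lap}, $W_t+\lambda^{-1}\int_0^tW_s\,dF_s$ is a local martingale. On $[0,\tau]$ it is dominated by $1+F_\tau/\lambda$. Hence
\[
\E e^{-\lambda^{-\alpha}A_{t\wedge\tau}(g)}\ge\E W_{t\wedge\tau}\ge\E e^{-F_0/\lambda}-\lambda^{-1}\E(F_\tau-F_0)\ge1-\lambda^{-1}\E F_\tau .
\]
Let $t\to\infty$ and use $1-e^{-a}\ge\frac12(1\wedge a)$.
\end{proof}

Together the lemmata give \emph{a priori} estimates that do not depend on $\sigma$.

\begin{proposition}\label{p:ap}
Let $(u,g)$ be admissible. Then the following hold for all $\lambda,T>0$.
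\begin{itemize}
\item[(1)] $\E[1\wedge\lambda^{-\alpha}A_\infty(g)]\le2|\mu|/\lambda$. In particular, $A_\infty(g)<\infty$ a.s.
\item[(2)] If $\Phi$ is smooth and bounded with bounded derivatives, then a.s.
\begin{equation}\label{eq:Y}
Y^\Phi_t=\langle u(t),\Phi(t)\rangle\quad\text{for a.e. }t.
\end{equation}
If also $\Phi\ge0$, then a.s.\ $Y^\Phi_t\ge0$ for all $t$.
\item[(3)] $u=G\mu+\K g$, and $\Pp(\|u\|_{q,T}>\lambda)\le C_T|\mu|/\lambda$, where $C_T=C(T,d,\alpha,q)$.
\item[(4)] $\E u\le G\mu$ almost everywhere.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{p:ap}]
First let $\Phi$ vanish for $x$ outside a compact set. For $\zeta\in C_c^\infty([0,\infty))$, integration by parts gives
\[
0=Y^{\zeta\Phi}_\infty=\int_0^\infty\zeta'(t)\big(\langle u(t),\Phi(t)\rangle-Y_t^\Phi\big)\,dt .
\]
A countable family of functions $\zeta$ yields \eqref{eq:Y}. This argument needs only the local integrability of $u$. If $\Phi\ge0$, then $Y^\Phi\ge0$ at all times, by right continuity.

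Take $\Phi=\phi_R$. Lemma \ref{l:low} applies to $\phi_Rg$, with $F_t=|\mu|+CR^{-2}\|u\|_{1,t}$ and $\tau_n=\inf\{t:\|u\|_{1,t}\ge n\}$. Letting $R\to\infty$ and then $n\to\infty$ proves (1).

For (2), apply \eqref{eq:Y} to $\phi_R\Phi$ and let $R\to\infty$. The stochastic integrals converge by (1) and \eqref{eq:up1}, and the other terms by dominated convergence.

Now take $\Phi=G^*\varphi$ with $\varphi\in C_c^\infty([0,\infty)\times\R^d)$. Then
\begin{equation}\label{eq:dual}
Y_t^\Phi+\int_0^t\!\!\int u\varphi=\iint\varphi\,G\mu+M_t(\Phi g),
\end{equation}
and $Y_t^\Phi=0$ for large $t$. By (K1), $u=G\mu+\K g$. Since $\|G\mu\|_{q,T}\le\|G\|_{q,T}|\mu|$, the bound in (3) follows from (1) and \eqref{eq:up1}. Finally, if $\varphi\ge0$, then \eqref{eq:dual} is a nonnegative local martingale and hence a supermartingale. This proves (4).
\end{proof}

\section{Solutions for superlinear coefficients below the critical exponent}\label{s:3}

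\begin{con}\label{a:sup}
We have $1<\gamma<p/\alpha$. The function $\sigma:[0,\infty)\to[0,\infty)$ satisfies $\sigma(0)=0$ and, for some $c_1>0$,
\[
|\sigma(a)-\sigma(b)|\le c_1(a+b)^{\gamma-1}|a-b|,\qquad a,b\ge0.
\]
\end{con}

\begin{theorem}\label{t:wp}
Under Assumption \ref{a:sup}, equation \eqref{eq:main} has exactly one solution $u$ for every finite measure $\mu$. It is predictable for the augmented filtration generated by $N$, and
\[
\Pp\big(\|u\|_{\alpha\gamma,T}>\lambda\big)\le C_T|\mu|/\lambda,\qquad \lambda,T>0.
\]
If $\sigma$ is nondecreasing, then $u$ is nondecreasing in $\mu$, and for $\mu\ne0$ we have a.s.\ $u>0$ almost everywhere in $(0,\infty)\times\R^d$.
\end{theorem}

\begin{remark}
For $\sigma(u)=u^\gamma$, the construction in \cite{My} gives a solution on some probability space. Theorem \ref{t:wp} shows that every such solution is a function of the noise. Its proof does not use \cite{My}, and existence and uniqueness do not require $\sigma$ to be monotone.
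\end{remark}

We fix some notation and prove three auxiliary results, Lemmata \ref{l:cut}--\ref{l:pos}. In this section
\[
q=\alpha\gamma\in(\alpha,p),\qquad \beta=\frac q{\gamma-1},\qquad\text{so that}\qquad \frac1\alpha=\frac1q+\frac1\beta .
\]
We extend $\sigma$ to an odd function. The bound in Assumption \ref{a:sup} then holds on $\R$, with $|a|+|b|$ in place of $a+b$.

For $\varrho>0$, let $\X_\varrho$ be the Banach space of real predictable fields with
\[
\|u\|_{\X_\varrho}:=\E\|e^{-\varrho t}u\|_q<\infty .
\]
By \eqref{eq:G}, $\kappa_\varrho:=\|e^{-\varrho t}G\|_q$ is finite and tends to $0$ as $\varrho\to\infty$. Also $G\mu\in\X_\varrho$. We have $e^{-\varrho t}\K[h]=I_k[e^{-\varrho s}h]$ with $k=e^{-\varrho t}G$, so \eqref{eq:up2} gives
\begin{equation}\label{eq:X}
\|\K[h]\|_{\X_\varrho}\le C\kappa_\varrho\,\E\|e^{-\varrho t}g\|_\alpha\qquad\text{if }|h|\le|g|z.
\end{equation}
By H\"older's inequality, for every $K>0$ there is therefore $\varrho(K)$ such that
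\begin{equation}\label{eq:half}
\|\K[h]\|_{\X_{\varrho(K)}}\le\tfrac12\|w\|_{\X_{\varrho(K)}}\qquad\text{if }|h|\le V|w|z\text{ and }\|V\|_\beta\le K\text{ a.s.},
\end{equation}
where $V\ge0$ is predictable. Finally, put $\theta_n(a)=1\wedge(n+1-a)^+$ and define the cut-off coefficient
\[
\sigma_n(u)(t,x)=\theta_n\big(\|u\|_{q,t}\big)\,\sigma(u(t,x)).
\]

\begin{lemma}\label{l:cut}
There is $C_n$, independent of $\varrho$, such that for all functions $u,v$ with $e^{-\varrho t}u,\ e^{-\varrho t}v\in L^q(\R_+\times\R^d)$,
\[
\big\|e^{-\varrho t}(\sigma_n(u)-\sigma_n(v))\big\|_\alpha\le C_n\big\|e^{-\varrho t}(u-v)\big\|_q .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:cut}]
Let $t_u$ and $t_v$ be the times at which $\|u\|_{q,t}$ and $\|v\|_{q,t}$ reach $n+1$. By symmetry, assume $t_u\le t_v\le\infty$. With $\theta^u(t)=\theta_n(\|u\|_{q,t})$,
\[
\sigma_n(u)-\sigma_n(v)=\theta^u\,(\sigma(u)-\sigma(v))+(\theta^u-\theta^v)\,\sigma(v).
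\]
The first term vanishes after $t_u$, and up to that time both running norms are at most $n+1$. By H\"older's inequality, its weighted norm is at most $c_1(2n+2)^{\gamma-1}\|e^{-\varrho t}(u-v)\|_q$.

The second term vanishes after $t_v$. We have $\|\sigma(v)\|_{\alpha,t_v}\le c_1(n+1)^\gamma$ and, for every $s$,
\[
e^{-\varrho s}|\theta^u(s)-\theta^v(s)|\le e^{-\varrho s}\|u-v\|_{q,s}\le\|e^{-\varrho t}(u-v)\|_q .
\]
The claim follows.
\end{proof}

In the next two lemmata, $w$ and $V\ge0$ are predictable fields such that $\|w\|_{q,T}+\|V\|_{\beta,T}<\infty$ a.s.\ for all $T$.

\begin{lemma}\label{l:uni}
Let $\tau$ be a stopping time. If $w=\K[h]$ and $|h|\le V|w|z$ on $[0,\tau]$, then $w=0$ on $[0,\tau]$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:uni}]
Let $\tau_K=\tau\wedge\inf\{t:\|w\|_{q,t}+\|V\|_{\beta,t}\ge K\}$ and $w_K=w\one_{[0,\tau_K]}$. By (K2) and \eqref{eq:half},
\[
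\|w_K\|_{\X_{\varrho(K)}}\le\tfrac12\|w_K\|_{\X_{\varrho(K)}}\le K/2 .
\]
Hence $w_K=0$. Let $K\to\infty$.
\end{proof}

\begin{lemma}\label{l:pos}
If $w=G\mu+\K(Vw)$, then $w\ge0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:pos}]
Set $V$ to zero after the time at which $\|V\|_{\beta,t}$ reaches $K$. By \eqref{eq:half}, the resulting equation has a solution in $\X=\X_{\varrho(K)}$, and by Lemma \ref{l:uni} it agrees with $w$ up to that time. We may thus assume that $\|V\|_\beta\le K$ and $w\in\X$.

Put $V_j=(V\wedge j)\one_{\{|x|\le j\}}$. By \eqref{eq:half}, there is $w_j\in\X$ with
\begin{equation}\label{eq:wj}
w_j=G\mu+\K\big[V_jw_j\,z\one_{\{z>1/j\}}\big],
\end{equation}
and
\[
\tfrac12\|w-w_j\|_\X\le\big\|\K\big[(V-V_j\one_{\{z>1/j\}})\,wz\big]\big\|_\X .
\]
The right-hand side tends to $0$ by the last claim of Lemma \ref{l:up}. It remains to show that $w_j\ge0$.

Let $(s_i,y_i,z_i)$ be the atoms of $N$ with $|y_i|\le j$ and $z_i>1/j$. There are finitely many in each bounded time interval. Let $b_j=\int_{1/j}^\infty z\,\nu(dz)$, and let $H(s,y;t,x)$ be the heat kernel killed at the bounded rate $b_jV_j$. By the Feynman--Kac formula, $0\le H(s,y;t,x)\le G_{t-s}(x-y)$. Define, successively between the times $s_i$,
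\[
\bar w(t,x)=\int H(0,y;t,x)\,\mu(dy)+\sum_{s_i<t}H(s_i,y_i;t,x)\,z_iV_j(s_i,y_i)\,\bar w(s_i,y_i).
\]
This field is nonnegative, adapted and left-continuous in $t>0$, hence predictable. By \eqref{eq:G}, it belongs to $L^1\cap L^q$ on bounded time intervals. Duhamel's formula for $H$ gives
\[
\bar w(t,x)=G\mu(t,x)+\sum_{s_i<t}G_{t-s_i}(x-y_i)\,z_i(V_j\bar w)(s_i,y_i)-b_j\,\big(G*(V_j\bar w)\big)(t,x),
\]
where $*$ is convolution in space-time. This is \eqref{eq:wj}. By Lemma \ref{l:uni}, $w_j=\bar w\ge0$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{t:wp}]
There are four steps.

\medskip\noindent
{\bf Step 1. Uniqueness.} Let $u,v$ be solutions with the same initial datum. By Proposition \ref{p:ap}(3), they have finite norms $\|\cdot\|_{q,T}$, and $u-v=\K(\sigma(u)-\sigma(v))$. Lemma \ref{l:uni}, with $V=c_1(u+v)^{\gamma-1}$, gives $u=v$.

\medskip\noindent
{\bf Step 2. The equation with cut-off.} By Lemma \ref{l:cut} and \eqref{eq:X}, the map $u\mapsto G\mu+\K\sigma_n(u)$ is a contraction of $\X_\varrho$ for large $\varrho$. Let $u_n$ be its fixed point, and put $g_n=\sigma_n(u_n)$. The Picard iterates, and hence $u_n$, are predictable for the augmented filtration of $N$.

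Since $\sigma$ is odd and nonnegative on $[0,\infty)$, we can write $g_n=Vu_n$ with $0\le V\le c_1|u_n|^{\gamma-1}$. By Lemma \ref{l:pos}, $u_n\ge0$, and so $g_n\ge0$.

We check that $(u_n,g_n)$ is admissible. Condition (2) of Definition \ref{d:sol} follows from (K1) with $\varphi=-\D\Phi$. Consequently \eqref{eq:Y} holds for $\Phi=\phi_R$. By H\"older's inequality,
\[
\int_0^T\!\!\int u_n|\Delta\phi_R|\le C_TR^{-2+d(1-1/q)}\|u_n\|_{q,T}.
\]
This tends to $0$ as $R\to\infty$, because $q<p$. Moreover $M(\phi_Rg_n)\to M(g_n)$ uniformly in probability, by \eqref{eq:up1}. Fatou's lemma now gives $\|u_n\|_{1,T}<\infty$ a.s.

\medskip\noindent
{\bf Step 3. Global existence.} Let $\tau_n=\inf\{t:\|u_n\|_{q,t}\ge n\}$. On $[0,\tau_n]$ we have $g_n=\sigma(u_n)$. By Lemma \ref{l:uni}, $u_n=u_{n+1}$ on $[0,\tau_n\wedge\tau_{n+1}]$, and therefore $\tau_n\le\tau_{n+1}$. Proposition \ref{p:ap}(3) applies to $(u_n,g_n)$ with a constant independent of $n$, so
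\[
\Pp(\tau_n\le T)\le C_T|\mu|/n .
\]
Thus $\tau_n\uparrow\infty$ a.s., and the field equal to $u_n$ on $[0,\tau_n]$ is a solution. The tail bound in the theorem is Proposition \ref{p:ap}(3).

\medskip\noindent
{\bf Step 4. Comparison and positivity.} Let $\sigma$ be nondecreasing, and let $u,v$ start from $\mu\ge\mu'$. Then
\[
u-v=G(\mu-\mu')+\K(V(u-v))\qquad\text{with}\qquad 0\le V\le c_1(u+v)^{\gamma-1}.
\]
By Lemma \ref{l:pos}, $u\ge v$.

Now let $u^\eps$ start from $\eps\mu$, $0<\eps<1$. By the tail bound, $\|u^\eps\|_{q,T}/\eps$ is bounded in probability. Since $\gamma>1$,
\[
A_T\big(\sigma(u^\eps)/\eps\big)\le c_1^\alpha\,\eps^{-\alpha}\|u^\eps\|_{q,T}^{\alpha\gamma}\to0\quad\text{in probability as }\eps\to0 .
\]
By \eqref{eq:up1}, $\|u^\eps/\eps-G\mu\|_{q,T}\to0$ in probability. On the set $\{u=0\}$ we have $u^\eps=0$, so $\|\one_{\{u=0\}}G\mu\|_{q,T}=0$ a.s. If $\mu\neq0$, then $G\mu>0$, and this set is null. This proves Theorem \ref{t:wp}.
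\end{proof}

\section{Nonexistence at and above the critical exponent}\label{s:4}

\begin{theorem}\label{t:non}
Let $\gamma\ge p/\alpha$, and let $\sigma$ be a Borel function with $\sigma(a)\ge c_0a^\gamma$ for some $c_0>0$ and all $a\ge0$. If $\mu\ne0$ and \eqref{eq:main} has a solution up to a stopping time $\tau$, then $\tau=0$ a.s.
\end{theorem}

\begin{remark}
The obstruction is that an $L^p$ function cannot absorb a Dirac mass under the heat flow. The same fact underlies the nonexistence theorem of Brezis and Friedman \cite{BF}. Here the noise itself supplies the Dirac masses, so smoothness of $\mu$ does not help.
\end{remark}

\begin{proof}[Proof of Theorem \ref{t:non}]
Put $g=\sigma(u)\one_{[0,\tau]}$. By Proposition \ref{p:ap}(1),
\begin{equation}\label{eq:fin}
c_0^\alpha\int_0^\tau\!\!\int u^{\alpha\gamma}\le A_\infty(g)<\infty\quad\text{a.s.}
\end{equation}

\noindent
{\bf Step 1. There is no jump before $\tau$.} Fix $\delta>0$. The atoms $(s,y,z)$ of $N$ with $g(s,y)z>\delta$ have compensator $C\delta^{-\alpha}A(g)$, so there are finitely many of them. Let $\rho$ be the time of the first one and $y_\rho$ its position. We show that $\Pp(\rho<\tau)=0$.

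We work on $\{\rho<\tau\}$. For $\eps\in(0,1)$, choose an $\mathcal F_\rho$-measurable point $y^\eps\in\mathbb Q^d$ with $|y^\eps-y_\rho|<\eps/2$. Put $\Phi=\phi_\eps(\cdot-y^\eps)$. As $\Phi$ takes countably many values, Proposition \ref{p:ap}(2) applies to it. Since $\Phi(y_\rho)=1$, we get $Y^\Phi_\rho\ge Y^\Phi_{\rho-}+\delta\ge\delta$. Set
\[
U_\eps=\eps^{-2}\int_\rho^{\rho+\eps^2}\!\!\int_{B_\eps(y^\eps)}u,\qquad S_\eps=\sup_t\big|M_t\big(\Phi g\one_{(\rho,\rho+\eps^2]}\big)\big| .
\]
For $t\in[\rho,\rho+\eps^2]$ we have $Y_t^\Phi\ge\delta-CU_\eps-S_\eps$. Averaging over $t$ and using \eqref{eq:Y},
\begin{equation}\label{eq:del}
\delta\le(1+C)U_\eps+S_\eps .
\end{equation}
The clock of the integrand in $S_\eps$ tends to $0$, so $S_\eps\to0$ in probability by \eqref{eq:up1}. By H\"older's inequality,
\[
U_\eps\le C\eps^{\,d-\frac{d+2}{\alpha\gamma}}\Big(\int_\rho^{\rho+\eps^2}\!\!\int u^{\alpha\gamma}\Big)^{1/(\alpha\gamma)} .
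\]
The exponent of $\eps$ is nonnegative because $\alpha\gamma\ge p$. Hence $U_\eps\to0$ on $\{\rho<\tau\}$, by \eqref{eq:fin}. In view of \eqref{eq:del}, this event is null.

\medskip\noindent
{\bf Step 2. Conclusion.} By Step 1, there is at most one atom with $gz>\delta$, namely at time $\tau$. The expected number of such atoms is $C\delta^{-\alpha}\E A_\infty(g)$. Letting $\delta\to0$ gives $g=0$. Then $u=G\mu>0$ by Proposition \ref{p:ap}(3), and \eqref{eq:fin} forces $\tau=0$.
\end{proof}

\section{The compact support property}\label{s:5}

\subsection{Setting and statement of the result}

\begin{con}\label{a:sub}
We have $0<\gamma<1$, and $\sigma$ is a Borel function with $\sigma(a)\ge c_0a^\gamma$ for some $c_0>0$ and all $a\ge0$.
\end{con}

For a solution $u$, let $\mathcal S\subset[0,\infty)\times\R^d$ be the closed support of the measure $u\,dt\,dx$. We put
\[
\mathcal R=\sup\{\sqrt t\vee|x|:(t,x)\in\mathcal S\},\qquad \chi=\frac{d+2-d\alpha\gamma}{\alpha(1-\gamma)}>0 .
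\]
In this section and the next, $q\in(\alpha,p)$ is fixed. Constants depend only on $d,\alpha,\gamma,q,c_0$, and in part (4) below also on $c_1$.

\begin{theorem}\label{t:csp}
Under Assumption \ref{a:sub}, every solution of \eqref{eq:main} has the following properties.
\begin{itemize}
\item[(1)] For $t>0$, the set $\mathcal S\cap([t,\infty)\times\R^d)$ is a.s.\ compact. It is nonempty with probability at most $C|\mu|t^{-\chi/2}$. In particular, $u$ dies out in finite time.
\item[(2)] For $t>0$ and $R\ge4\sqrt t$,
\[
\Pp\big(\exists\,(s,x)\in\mathcal S:\ s\le t,\ \operatorname{dist}(x,\supp\mu)\ge R\big)\le C|\mu|\,t^{-\chi/2}e^{-cR^2/t}.
\]
\item[(3)] If $\supp\mu\subset\overline B_{R/2}$, then $\Pp(\mathcal R>R)\le C|\mu|R^{-\chi}$. In particular, $\mathcal S$ is a.s.\ compact whenever $\supp\mu$ is compact.
\item[(4)] If also $\sigma(a)\le c_1a^\gamma$ for all $a\ge0$, then $\Pp(\mathcal R>R)\ge c\min\{1,|\mu|R^{-\chi}\}$ for all $R>0$.
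\end{itemize}
\end{theorem}

\begin{remark}
For $\sigma(u)=u^\gamma$, solutions exist by \cite{My}. Part (3) contains the support theorem of \cite{Hu} and adds the ranges $\gamma\le2-\alpha$ for $d=1$ and $\gamma<1/\alpha$ for $d\ge2$. For $\gamma=1/\alpha$ one finds $\chi=2/(\alpha-1)$, the familiar exponent of super-Brownian motion with stable branching. The restriction $\gamma<1$ is necessary: solutions are positive for $\gamma=1$ by \cite{BL}, and for $1<\gamma<p/\alpha$ by Theorem \ref{t:wp}.
\end{remark}

The theorem rests on a local estimate, in the spirit of the hitting estimates for super-Brownian motion in \cite{DIP}. Write
\[
Q_\ell=Q_\ell(t_0,x_0)=(t_0-\ell^2,t_0+\ell^2)\times B_\ell(x_0),
\]
and extend $u$ by zero to negative times.

\begin{proposition}[The local estimate]\label{p:loc}
Let Assumption \ref{a:sub} hold and let $u$ be a solution. If $Q_{2\ell}$ does not meet $\{0\}\times\supp\mu$, then
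\[
\Pp(\mathcal S\cap Q_\ell\ne\emptyset)\le C\ell^{-\chi-2}\iint_{Q_{2\ell}}G\mu\,dx\,dt .
\]
\end{proposition}

Its proof is given in Section \ref{s:6}. Both there and below we use a scaling property. Let $b=\chi-d$ and note that $\chi=b\gamma+(d+2)/\alpha$. For $\ell>0$, define
\begin{equation}\label{eq:sc}
u^\ell(t,x)=\ell^{-b}u(\ell^2t,\ell x),\qquad \mu^\ell(B)=\ell^{-\chi}\mu(\ell B),\qquad \sigma^\ell(a)=\ell^{-b\gamma}\sigma(\ell^ba).
\end{equation}
The image of $N$ under $(t,x,z)\mapsto(\ell^{-2}t,\ell^{-1}x,\ell^{-(d+2)/\alpha}z)$ again has intensity $m$. A change of variables in Definition \ref{d:sol} shows that $u^\ell$ solves \eqref{eq:main} for this noise, the filtration $(\mathcal F_{\ell^2t})$ and the data $\mu^\ell,\sigma^\ell$. The constants $c_0$ and $c_1$ are unchanged.

\subsection{Proof of the support theorem}

\begin{proof}[\bf Proof of Theorem \ref{t:csp}]
{\bf Step 1. Parts (1)--(3).} For $j\ge0$, let $\ell_j^2=2^jt/8$. Cover the slab $[2^jt,2^{j+1}t]\times\R^d$ by cylinders $Q_{\ell_j}$ centred in it, such that the doubled cylinders have bounded overlap. The doubled cylinders lie in $(0,20\ell_j^2)\times\R^d$, and $\int G\mu(s,x)\,dx=|\mu|$. By Proposition \ref{p:loc}, the expected number of all these cylinders that meet $\mathcal S$ is at most
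\[
C\sum_{j\ge0}\ell_j^{-\chi}|\mu|\le C|\mu|t^{-\chi/2}.
\]
This number is therefore a.s.\ finite, and (1) follows.

For (2), cover $[0,t]\times\{x:\operatorname{dist}(x,\supp\mu)\ge R\}$ in the same way, with $\ell=\sqrt t$. The doubled cylinders lie in the region where $s\le5t$ and $\operatorname{dist}(x,\supp\mu)\ge R/2$. The integral of $G\mu$ over that region is at most $Ct|\mu|e^{-cR^2/t}$, and Proposition \ref{p:loc} gives (2).

Part (3) follows from (1) and (2), with $t=R^2/64$ and with $R/2$ in place of $R$.

\medskip\noindent
{\bf Step 2. Part (4).} By \eqref{eq:sc} we may take $R=1$. Put $g=\sigma(u)$, $A=A_1(g)$ and $\Omega_0=\{\mathcal R\le1\}$. By Proposition \ref{p:ap}(2) with $\Phi=1$, the process $|\mu|+M_t(g)$ is nonnegative, and on $\Omega_0$ it vanishes at $t=1$. The process $W$ in \eqref{eq:W}, with $F\equiv|\mu|$, is a bounded martingale. Hence
\[
1-e^{-|\mu|/\lambda}=\E[1-W_1]\le\Pp(\Omega_0^c)+\E\big[1\wedge\lambda^{-\alpha}A\,;\,\Omega_0\big].
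\]
On $\Omega_0$, H\"older's inequality gives $A\le C\|u\|_{q,1}^{\alpha\gamma}$. So, by parts (1) and (3) of Proposition \ref{p:ap}, for every $a>0$,
\begin{align*}
\E\big[1\wedge\lambda^{-\alpha}A\,;\,\Omega_0\big]&\le\lambda^{-\alpha}\E[A\wedge a]+\Pp(A>a,\ \Omega_0)\\
&\le2|\mu|\lambda^{-\alpha}a^{1-1/\alpha}+C|\mu|a^{-1/(\alpha\gamma)} .
\end{align*}
Take $a=\lambda^{\alpha(1+\gamma)/2}$ with $\lambda\ge1$. Since $\gamma<1<\alpha$, the last line is at most $C|\mu|\lambda^{-1-\eps}$ for some $\eps=\eps(\alpha,\gamma)>0$. Finally take $\lambda=\lambda_0(1\vee|\mu|)$ with $\lambda_0$ a large constant. Then
\[
\Pp(\mathcal R>1)\ge\frac{|\mu|}\lambda\Big(\frac12-C\lambda_0^{-\eps}\Big)\ge\frac{1\wedge|\mu|}{4\lambda_0}.
\]
This proves Theorem \ref{t:csp}, given Proposition \ref{p:loc}.
\end{proof}

\section{Verification of the local estimate}\label{s:6}

By \eqref{eq:sc} it is enough to treat $\ell=1$. Put $g=\sigma(u)$ and $D_n=Q_{1+2^{-n}}$ for $n\ge0$, so that $Q_1\subset D_{n+1}\subset D_n\subset Q_2$. Define the running norms
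\[
X_n(t)=\|u\one_{D_n}\|_{1,t}.
\]
These are continuous, adapted and nondecreasing in $t$. The next lemma is the only place where $\gamma<1$ enters the iteration.

\begin{lemma}\label{l:it}
There are $\eta\in(0,1)$ and $C>0$ such that, for every stopping time $\tau\le\infty$, every $n\ge0$ and every $y>0$,
\[
\Pp\big(X_{n+1}(\tau)>y\big)\le C4^n\,y^{\eta-1}\,\E X_n(\tau).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{l:it}]
Choose $\psi\in C_c^\infty(D_n)$ with $0\le\psi\le1$, $\psi=1$ on $D_{n+1}$ and $|\D\psi|+|\nabla\psi|\le C4^n$. By the assumption on $Q_2$, $\psi(0)\mu=0$. Fix exponents
\[
s_0=\min\{\alpha\gamma,\tfrac12\},\qquad 1<s_1<\min\{q,\tfrac{d+2}{d+1}\},
\]
and write $v=u\one_{D_{n+1}}\one_{[0,\tau]}$ and $e=4^n\E X_n(\tau)$.

\medskip\noindent
{\bf Step 1. A bound in $L^{s_0}$.} Since $Y^\psi\ge0$, we have $M_t(\psi g)+C4^nX_n(t)\ge0$ for all $t$. By Lemma \ref{l:low},
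\begin{equation}\label{eq:cl}
\E\big[1\wedge\lambda^{-\alpha}A_\tau(\psi g)\big]\le Ce/\lambda,\qquad\lambda>0 .
\end{equation}
H\"older's inequality on $Q_2$ and Assumption \ref{a:sub} give
\[
\|v\|_{s_0}\le C\|v\|_{\alpha\gamma}\le CA_\tau(\psi g)^{1/(\alpha\gamma)} .
\]
Therefore
\begin{equation}\label{eq:s0}
\Pp\big(\|v\|_{s_0}>\lambda^{1/\gamma}\big)\le Ce/\lambda .
\end{equation}

\noindent
{\bf Step 2. A bound in $L^{s_1}$.} Use $\Phi=\psi\,G^*\varphi$ in Definition \ref{d:sol}, with $\varphi\in C_c^\infty([0,\infty)\times\R^d)$. We have
\[
\D\Phi=-\psi\varphi+(G^*\varphi)\,\D\psi+\nabla\psi\cdot\nabla G^*\varphi .
\]
As $\varphi$ is arbitrary, (K1) yields
\[
\psi u=G*(u\,\D\psi)-\sum_{i=1}^d\partial_iG*(u\,\partial_i\psi)+\K(\psi g).
\]
We restrict this identity to $D_{n+1}$ and to times $t\le\tau$. Only the values of $u$ and $g$ on $[0,\tau]$ are then involved, by (K2). Time differences within $Q_2$ are less than $8$, so $G$ can be replaced by $k=G\one_{[0,8]}$. By Young's inequality and \eqref{eq:G} for the first two terms, and H\"older's inequality on $Q_2$ for the third,
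\[
\|v\|_{s_1}\le C4^nX_n(\tau)+C\big\|I_k[\psi g\one_{[0,\tau]}z]\big\|_q .
\]
Markov's inequality, \eqref{eq:up1} and \eqref{eq:cl} give
\begin{equation}\label{eq:s1}
\Pp\big(\|v\|_{s_1}>\lambda\big)\le Ce/\lambda .
\end{equation}

\noindent
{\bf Step 3. Interpolation.} Let $\vartheta\in(0,1)$ satisfy $1=\vartheta/s_0+(1-\vartheta)/s_1$. Then
\[
X_{n+1}(\tau)=\|v\|_1\le\|v\|_{s_0}^{\vartheta}\,\|v\|_{s_1}^{1-\vartheta}.
\]
Because $\gamma<1$, the relation $(1-\eta)^{-1}=\vartheta/\gamma+1-\vartheta$ defines a number $\eta\in(0,1)$. By \eqref{eq:s0} and \eqref{eq:s1},
\[
\Pp\big(X_{n+1}(\tau)>\lambda^{1/(1-\eta)}\big)\le Ce/\lambda .
\]
Take $\lambda=y^{1-\eta}$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{p:loc}]
Let $B=4^{1/\eta}$ and $x_n=\delta B^{-n}$, where $\delta>0$ is chosen below. For $J\in\mathbb N$, define
\[
\tau^J=\inf\{t\ge0:\ X_n(t)\ge x_n\text{ for some }n\le J\},\qquad e_n=\E X_n(\tau^J).
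\]
By continuity, $X_n(\tau^J)\le x_n$ for all $n\le J$. On $\{\tau^J<\infty\}$, equality holds for at least one such $n$. For $n<J$, Lemma \ref{l:it} gives
\[
e_{n+1}=\int_0^{x_{n+1}}\Pp\big(X_{n+1}(\tau^J)>y\big)\,dy\le C_*4^nx_{n+1}^\eta\,e_n\le C_*\delta^\eta e_n ,
\]
where $C_*$ does not depend on $n$, $J$ or $\delta$. Choose $\delta$ with $C_*\delta^\eta=1/(2B)$. Then $e_n/x_n\le2^{-n}e_0/\delta$ for $n\le J$. By Markov's inequality and Proposition \ref{p:ap}(4),
\[
\Pp(\tau^J<\infty)\le\sum_{n=0}^J\frac{e_n}{x_n}\le\frac{2e_0}\delta\le\frac2\delta\iint_{Q_2}G\mu\,dx\,dt .
\]
The events $\{\tau^J<\infty\}$ increase with $J$, so their union obeys the same bound. Outside this union, $\iint_{Q_1}u\le X_n(\infty)\le x_n$ for every $n$. Hence $u=0$ a.e.\ in the open set $Q_1$, which means that $\mathcal S\cap Q_1=\emptyset$. This proves Proposition \ref{p:loc}, and with it Theorem \ref{t:csp}.
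\end{proof}

\appendix
\section{Poisson integrals with values in $L^q$}\label{s:A}

Let $E=L^q(\R_+\times\R^d)$ with $1<q<\infty$, and let $r=q\wedge2$. The space $E$ has martingale type $r$. For predictable $E$-valued integrands $H$, the compensated Poisson integral therefore satisfies
\begin{equation}\label{eq:type}
\E\Big\|\int H\,d\widetilde N\Big\|_E^r\le C_q\,\E\int\|H\|_E^r\,dm,\qquad \E\Big\|\int H\,d\widetilde N\Big\|_E\le2\,\E\int\|H\|_E\,dm ,
\end{equation}
and it is defined whenever one of the right-hand sides is finite. For the first inequality, see Brze\'zniak and Hausenblas \cite{BH}. In the second case the integral is the pathwise difference $\int H\,dN-\int H\,dm$.

Splitting $H$ according to whether $\|H\|_E\le1$, and stopping, extends the integral to all predictable $H$ with $\int\Psi(\|H\|_E)\,dm<\infty$ a.s. The extension is linear and commutes with bounded linear maps. It vanishes a.s.\ on any event on which $H$ vanishes identically.

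Translations are continuous in $E$ and $\|k(\cdot-s,\cdot-y)\|_E=\|k\|_E$, so this construction defines $I_k[h]$. Pairing with $\varphi$ gives (K1). The restriction of $\K[h]$ to $[0,t]\times\R^d$ involves only $h\one_{[0,t]}$. Applying this on the events $\{\tau\ge t\}$, for rational $t$, gives (K2).

The same observation shows that this restriction is $\mathcal F_t$-measurable. Hence the averages of $\K[h]$ over $((t-1/n)^+,t)\times B_{1/n}(x)$ are adapted and continuous for $t>0$, and so predictable. By Lebesgue's differentiation theorem they converge almost everywhere, which provides a predictable version of $\K[h]$.

\end{document}
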